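\documentclass{amsart}
\usepackage{amssymb, hyperref, fullpage}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fB}{\mathfrak B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\N}{\mathrm N}
\newcommand{\bs}{\backslash}

\begin{document}

\title{Quantum unique ergodicity for $GL(2)$ over number fields in all aspects}
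\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of $GL(2)$ over a fixed number field, of arbitrary level, central character and archimedean type. It is shown that the mass of every unit vector in $\pi$ is equidistributed, apart from the obstruction caused by quadratic self-twists. The error is a negative power of the logarithm of the analytic conductor of the adjoint lift, uniformly in the vector. Neither the Ramanujan conjecture nor any unproved subconvex bound is assumed. In particular, quantum unique ergodicity holds in the level aspect for Hilbert and Bianchi newforms of every level and character.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The arithmetic form of the conjecture of Rudnick and Sarnak \cite{RS} leads to the following question.
\vskip 10pt
\centerline{\it Is the mass of every vector in a cuspidal representation of $GL(2)$ of large conductor equidistributed?}
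\vskip 10pt

Over $\Q$ and at level one, equidistribution was proved for Maass forms by Lindenstrauss \cite{L} and Soundararajan \cite{So}, and for holomorphic forms by Holowinsky and Soundararajan \cite{HS}. Kowalski, Michel and VanderKam \cite{KMV} conjectured the analogue for large level. For holomorphic newforms with trivial character this was settled by Nelson \cite{N1} when the level is squarefree and by Nelson, Pitale and Saha \cite{NPS} in general. Hu \cite{Hu} allowed ramified test functions. Recently Huang \cite{Hua}, Thorner, and Zenz \cite{Z} independently removed the Ramanujan conjecture from the Holowinsky--Soundararajan method, obtaining a logarithmic rate for Maass forms of level one. Huang remarks that his method extends to squarefree level and trivial character.

Over other number fields the known results for cusp forms keep the level fixed. Marshall \cite{Ma} and Nelson \cite{N2} treat forms of large weight, using the Ramanujan conjecture, and Shem-Tov and Silberman \cite{SS} treat Maass forms by ergodic methods. Nelson \cite{N3} has shown that general forms of the conjecture would follow from subconvexity for triple product $L$-functions.

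Theorem \ref{t:main} answers the question unconditionally over every number field. The representation may vary at all places at once, and the vector is arbitrary. It may be a newform, an oldform, a minimal vector, or a microlocal lift at any set of places. The case of newforms is written out in Corollary \ref{c:new}. To our knowledge it is new for all Hilbert and Bianchi forms of growing level, and over $\Q$ for nontrivial characters.

The plan of the proof is that of \cite{HS}. We use the triple product formula when $L(1,\Ad\pi)$ is not small, and a sieve when it is small. Our weak subconvex bound is an adaptation of \cite{ST}. The use of H\"older's inequality and of an eighth moment in the sieve is taken from \cite{Z}. Our treatment of the local integrals builds on \cite{MV}, \cite{NPS} and \cite{N3}. Two further ingredients are needed. The first is local. Averaging over a maximal compact subgroup treats the Fourier expansions at all cusps together, and in section \ref{s:local} we bound these averages with no $\varepsilon$-loss and with decay in the $K$-type. The second concerns escape of mass. The argument of \cite{So}, which is used in \cite{Hua} and \cite{Z}, needs Hecke relations at small primes, and these are absent when $\pi$ is supercuspidal at all small primes. In Proposition \ref{p:sieve} we show instead that the possible loss in the diagonal sum is bounded by the gain in the shifted sums. This turns out to be enough.

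\section{Cusp forms, conductors and $K$-types}\label{s:setup}

Fix a number field $F$ of degree $d$ with adele ring $\A$. Let $G=GL(2)$, with center $Z$ and upper triangular subgroup $B$. Give $X=Z(\A)G(F)\bs G(\A)$ its invariant probability measure. At a finite place $v$ we write $\fo_v$, $\fp_v$, $q_v$ for the integers, the prime ideal and its norm. Put $K=\prod K_v$, where $K_v$ is $SO(2)$, $SU(2)$ or $GL(2,\fo_v)$. Let
$$n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\qquad \mathbf y\big(z\,n(x)a(y)k\big)=|y|\quad(z\in Z,\ k\in K),$$
both locally and globally. Absolute values are normalized.

Let $\pi=\otimes\pi_v$ be a cuspidal automorphic representation of $G(\A)$ with unitary central character, regarded as a Hilbert space of functions. The exponents of each $\pi_v$ are at most $\theta=7/64$ by \cite{BB}. The adjoint lift $\Ad\pi$ is automorphic, and it is cuspidal unless $\pi$ is dihedral \cite{GJ}. Global $L$-functions are written without archimedean factors. Put
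$$L_v(s)=L(s,\pi_v\times\bar\pi_v)=\zeta_v(s)L(s,\Ad\pi_v).$$
For finite $v$ let $Q_v$ be the norm of the conductor of $\pi_v\times\bar\pi_v$. Then either $Q_v=1$ and $\pi_v$ is a twist of an unramified representation, or $Q_v\ge q_v^2$ and $\pi_v$ is tempered. For archimedean $v$ write $L_v(s)=\prod_j\Gamma_\R(s+\mu_j)$ and let $Q_v=\prod_j(1+|\mu_j|)$. Thus $Q=Q(\pi)=\prod Q_v$ is comparable to the analytic conductor $C(\Ad\pi)$.

\begin{definition}{\bf (Height of a $K$-type)}
Let $\tau_v$ be an irreducible representation of $K_v$. If $v$ is real and $\tau_v$ has weight $m$, put $H(\tau_v)=1+|m|$. If $v$ is complex, put $H(\tau_v)=\dim\tau_v$. If $v$ is finite, put $H(\tau_v)=q_v^m$, where $m\ge0$ is least such that $\tau_v$ is trivial on
$$K^1_v(m)=\ker\big(SL(2,\fo_v)\to SL(2,\fo_v/\fp_v^m)\big).$$
The height of $\tau=\otimes\tau_v$ is $H(\tau)=\prod H(\tau_v)$.
\end{definition}

The types of bounded height span a finite dimensional subspace of $\pi$. At a finite place a type of height $1$ occurs only if $Q_v=1$, and it is then spanned by the twist of the spherical vector.

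\begin{theorem}\label{t:main}
There exists $\delta=\delta(F)>0$ with the following property. Let $\Psi\in C_c^\infty(X)$ be $K$-finite, and let $\Psi_0$ be its orthogonal projection to the span of the functions $\chi\circ\det$, where $\chi$ is a Hecke character with $\chi^2=1$. Let $\varphi,\varphi'$ be unit vectors in any cuspidal representation $\pi$, and suppose that all $K$-types occurring in $\varphi$ have height at least $H\ge 1$. Then
$$\int_X(\Psi-\Psi_0)\,\varphi\,\overline{\varphi'}\;\ll_{F,\Psi}\;(\log 2QH)^{-\delta}.$$
\end{theorem}

One may always take $H=1$. The term $\Psi_0$ cannot be omitted, but $\int\chi(\det)\varphi\overline{\varphi'}=0$ unless $\pi\cong\pi\otimes\chi$. Since the functions $\Psi$ are uniformly dense in $C_c(X)$, we obtain the following.

\begin{corollary}
Let $\pi_j$ be non-dihedral with $Q(\pi_j)\to\infty$, and let $\varphi_j\in\pi_j$ be any unit vectors. Then the measures $|\varphi_j|^2dg$ converge weakly to the invariant probability measure on $X$.
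\end{corollary}

For the proof we may assume that $\Psi$ is real. Put $\Theta=\Psi-\Psi_0$. This function is $K$-finite, and it is bounded together with its derivatives. Define a self-adjoint operator $\cM$ on $\pi$ by
$$\langle\cM\varphi,\varphi'\rangle=\int_X\Theta\,\varphi\,\overline{\varphi'}.$$
Fix a finite set $S$ of places whose finite members generate the class group. We require $S$ to contain the archimedean places, those dividing the different, those where $\Psi$ is not $K_v$-invariant, and those where $q_v$ is below a large absolute constant. Global implied constants may depend on $F$ and $\Psi$. We write $U\lesssim V$ if $U\ll_\varepsilon(\log 2Q)^\varepsilon V$ for every $\varepsilon>0$.

\section{Local Whittaker functions averaged over $K_v$}\label{s:local}

In this section $v$ is a fixed place, $q=q_v$, all vectors are $K_v$-finite, and implied constants are absolute. Realize $\pi_v$ in its Whittaker model for the standard character $\psi$, which is unramified if $v$ is finite. (Another choice of $\psi$ only rescales the variable $y$ below.) Let $dy$ be the self-dual measure and $d^\times y=c_v\,dy/|y|$, where $c_v=\zeta_v(1)$ for finite $v$ and $c_v=1$ otherwise. The inner product is $\int W\overline{W'}(a(y))\,d^\times y$. Put
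$$\Phi_W(y)=\int_{K_v}|W(a(y)k)|^2dk,\qquad J(s;W,W')=\int_{K_v}\int_{F_v^\times}W\overline{W'}\big(a(y)k\big)\,|y|^{s-1}d^\times y\,dk.$$
The integral $J$ converges absolutely for $\Re s>2\theta$. It is a $K_v$-invariant sesquilinear form, so distinct $K_v$-types are orthogonal for it, and $J(1)$ is the inner product. We write $\|J(s)\|$ for the norm of this form. For finite $v$ put
$$J^\natural(s)=\frac{\zeta_v(2s)L_v(1)}{L_v(s)\zeta_v(2)}\,J(s).$$
The unramified Rankin--Selberg computation says that $J^\natural(s;W,W)=\|W\|^2$ if $W$ has height $1$.

\begin{lemma}\label{l:convex}
For $1/4\le\sigma\le1$ we have $\|J(\sigma)\|\ll Q_v^{(\sigma-1)/2}$. If $v$ is finite and $Q_v>1$, then
$$\|J^\natural(s)\|\le e^{O(1/q)}\,Q_v^{(\Re s-1)/2},\qquad(1/4\le\Re s\le1).$$
\end{lemma}

\begin{proof}
Fix unit vectors $W,W'$. By the local functional equation \cite{J}, the function $J^*(s)=\zeta_v(2s)J(s)/L_v(s)$ is entire and $J^*(1-s)=\epsilon(s)J^*(s)$. Here $|\epsilon(s)|=Q_v^{1/2-\Re s}$ for finite $v$ and $|\epsilon(s)|=1$ otherwise. On $\Re s=1$ we have $|J(s)|\le1$.

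Let $v$ be finite. The function $Q_v^{(1-s)/2}J^*(s)$ is bounded in vertical strips. On $\Re s=1$, and hence on $\Re s=0$, it is at most $\zeta_v(2)\sup_t|L_v(1+it)|^{-1}$ in absolute value. This is $O(1)$, and it is $e^{O(1/q)}$ if $\pi_v$ is tempered. Both claims follow from the Phragm\'en--Lindel\"of principle, since $L_v(\sigma)\ll1$ for $\sigma\ge1/4>2\theta$.

Let $v$ be archimedean and put $P(s)=\prod_j(s+\mu_j)/(s+\mu_j+2)$. The $\mu_j$ are stable under conjugation and $\Re\mu_j\ge-2\theta$. By the functional equation, $P(s)J(s)$ is holomorphic and of polynomial growth in $0\le\Re s\le1$. It is bounded by $1$ on $\Re s=1$, and Stirling's formula gives
$$P(it)J(it)\ll(1+|t|)^{O(1)}\prod_j(1+|it+\mu_j|)^{-1/2}\ll(1+|t|)^{O(1)}Q_v^{-1/2}.$$
Now apply Phragm\'en--Lindel\"of to $e^{s^2}P(s)J(s)$, and note that $|P(\sigma)|\gg1$ for $\sigma\ge1/4$.
\end{proof}

\begin{lemma}\label{l:decay}
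Put $\eta=1/144$. If $W$ is a unit vector of type $\tau$, then $J(\sigma;W,W)\ll H(\tau)^{-2\eta}$ for $1/3\le\sigma\le2/3$.
\end{lemma}

\begin{proof}
Write $H=H(\tau)$, which we may assume is large. It is enough to show that
\begin{equation}\label{e:small}
\int_{|y|<H^{1/2}}\Phi_W(y)\,d^\times y\ll H^{-1/8}.
\end{equation}
Indeed, the range $|y|\ge H^{1/2}$ contributes at most $H^{-1/6}$ to $J(\sigma)$. By H\"older's inequality, \eqref{e:small} and $J(1/4)\ll1$, the other range contributes $O(H^{-1/72})$.

{\bf (1)} Let $v$ be finite and $H=q^m$. For $j\ge0$, averaging over $n(\fp^j)$ multiplies $W(a(y))$ by the indicator function of $|y|\le q^j$. So by Schur's lemma
$$\int_{|y|\le q^j}\Phi_W(y)\,d^\times y=\frac{\dim\tau^{n(\fp^j)}}{\dim\tau}.$$
If $m=1$ take $j=0$. The restriction of $\tau$ to $SL(2,\fo)$ is a sum of nontrivial irreducible representations of $SL(2,\mathbb F_q)$. Each has dimension at least $(q-1)/2$ and at most two independent unipotent invariants. The ratio is therefore $O(1/q)$.

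If $m\ge2$ take $j=\lceil m/2\rceil$ and $r=m-j\ge m/3$. Then $K^1_v(j)/K^1_v(m)\cong\mathfrak{sl}_2(\fo/\fp^r)$. Its characters in $\tau$ form one $K_v$-orbit and have equal multiplicities. Each is given by a linear form $\xi$ on $\mathfrak{sl}_2(\fo)$, which is primitive because $m$ is minimal. The ratio is the proportion of $k\in K_v$ with
$$\xi\Big(k\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)k^{-1}\Big)\equiv0\pmod{\fp^r}.$$
Up to a unit, the left side is a primitive binary quadratic form in the first column of $k$. So the proportion is $O(q^{-r/2})=O(H^{-1/6})$.

At archimedean places we use the function
$$\omega(x)=\int_{K_v}\langle n(x)kW,kW\rangle\,dk=\int\psi(xy)\Phi_W(y)\,d^\times y.$$
By means of a Fej\'er kernel, the left side of \eqref{e:small} is bounded by a constant times the mean of $|\omega(x)|$ over $|x|\le H^{-1/2}$. It therefore suffices to prove that $\omega(x)\ll(H|x|)^{-1/4}$ for small $x$.

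{\bf (2)} Let $v$ be real, $\tau$ of weight $m$, and $\lambda\ll Q_v$ the Laplace eigenvalue. If $m^2\le100(1+|\lambda|)$ the lemma follows from Lemma \ref{l:convex}, so assume otherwise. The real function $\phi(t)=\langle a_tW,W\rangle$, with $a_t=\operatorname{diag}(e^{t/2},e^{-t/2})$, satisfies the Casimir equation
$$\phi''+\coth(t)\,\phi'+\Big(\lambda+\frac{m^2}{4\cosh^2(t/2)}\Big)\phi=0.$$
Also $|\phi|\le1$ and $|\phi'|^2\le-\phi''(0)\ll m^2$. The function $\Upsilon=\phi\sqrt{\sinh t}$ satisfies $\Upsilon''+p\Upsilon=0$, where
$$p(t)=\lambda-\frac14+\frac{m^2}{4\cosh^2(t/2)}+\frac1{4\sinh^2t}$$
is decreasing and is $\gg m^2$ on $(0,1]$. Hence $\Upsilon'^2+p\Upsilon^2$ is nonincreasing. It is $O(|m|)$ at $t=1/|m|$, so $\phi(t)\ll\min(1,|mt|^{-1/2})$ on $(0,1]$. This suffices, because $n(x)\in K_va_tK_v$ with $t\asymp|x|$.

{\bf (3)} Let $v$ be complex. Then $\pi_v$ is a principal series in which $\tau$ occurs once, and $\omega(x)\dim\tau$ is the trace of the compression of $n(x)$ to $\tau$. Compute this trace in the induced model, where $n(x)$ acts by $f(k)\mapsto\jmath(k)f(k')$ with $\jmath\ll1$ and $kn(x)\in Bk'$. For a suitable unit weight vector $e\in\tau$ we obtain
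$$\omega(x)=\int_{K_v}\jmath(k)\,\langle\tau(k'k^{-1})e,e\rangle\,dk.$$
The theorem of Haagerup and Schlichtkrull \cite{HaS} bounds this matrix coefficient by $O(H^{-1/4}|\sin\beta|^{-1/2})$, where $\beta$ is the angle between the points of the Riemann sphere defined by $k$ and $k'$. These points are $w$ and $w+x$, so $|\sin\beta|\gg(x\bar x)^{1/2}/(1+w\bar w)$. Since $(1+w\bar w)^{1/2}$ is integrable on the sphere and $|x|=x\bar x$, the claim follows.
\end{proof}

Let $\Xi_s(g)=\int_{K_v}\mathbf y(kg)^sdk$ be the spherical function, and let $dg=|y|^{-1}dx\,d^\times y\,dk$. The next lemma is a form of \cite[Lemma 3.4.2]{MV}.

\begin{lemma}\label{l:triple}
For $1/3\le\Re s\le2/3$,
$$\int_{Z\bs G(F_v)}\langle gW,W\rangle\overline{\langle gW',W'\rangle}\,\Xi_s(g)\,dg=c_v\,J(s;W,W')\,J(1-s;W',W).$$
\end{lemma}

\begin{proof}
The left side is
$$\iiiint\langle n(x)a(y)k_1W,k_2W\rangle\overline{\langle n(x)a(y)k_1W',k_2W'\rangle}\,|y|^{s-1}dx\,d^\times y\,dk_1\,dk_2.$$
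By Plancherel's theorem the integral over $x$ is $c_v\int W\overline{W'}(a(ty)k_1)\,W'\overline W(a(t)k_2)\,|t|^{-1}d^\times t$. Now replace $y$ by $y/t$. When $W=W'$ and $s$ is real all integrands are nonnegative. This case gives absolute convergence in general, by Cauchy--Schwarz.
\end{proof}

\section{$L$-functions of the adjoint lift}\label{s:L}

At a finite place with $Q_v=1$, let $\lambda(\fp^j)$ be the normalized Hecke eigenvalues of an unramified unitary twist of $\pi_v$, and put $t_\fp=|\lambda(\fp)|^2$. Let $b_\pi(\fp^j)$ be the trace of the $j$-th power of the Satake parameter of $\Ad\pi_v$, so that $b_\pi(\fp)=t_\fp-1$. The first lemma is essentially \cite[Lemma 3.1]{Z}.

\begin{lemma}\label{l:primes}
Let $\fp$ run over the primes with $Q_\fp=1$. For $0<\varepsilon\le 2$,
\begin{equation}\label{e:eighth}
\sum_{\fp}\sum_{j\ge1}\frac{|b_\pi(\fp^j)|^4\log\N\fp}{\N\fp^{j(1+\varepsilon)}}\ll_F\frac1\varepsilon+\log 2Q.
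\end{equation}
If $\pi$ is not dihedral, then
\begin{equation}\label{e:second}
\sum_{\N\fp\le Q}\frac{t_\fp}{\N\fp}\le\log\log3Q+\log L(1,\Ad\pi)+O_F(1).
\end{equation}
In particular $L(1,\Ad\pi)\gg1/\log 2Q$ in this case.
\end{lemma}

\begin{proof}
Let $A^4\pi$ be the self-dual symmetric fourth power. By \cite{K}, \cite{KS} and \cite{He}, $\Pi=1\boxplus\Ad\pi\boxplus A^4\pi$ is an isobaric sum of unitary cuspidal representations, of conductor $\ll Q^{O(1)}$. The coefficients of $-L'/L(s,\Pi\times\bar\Pi)$ are nonnegative \cite{HR}, and they include the numerators in \eqref{e:eighth}. In the Hadamard expansion at $s=1+\varepsilon$ the zeros contribute negatively, which gives \eqref{e:eighth}.

Let $\pi$ be non-dihedral and write $L(s)=L(s,\Ad\pi)$. The function $\zeta_F(s)^2L(s)^3L(s,A^4\pi)$ is the Rankin--Selberg square of $1\boxplus\Ad\pi$. It has a double pole at $1$ and a triple zero at each zero $\rho$ of $L(s)$. By the argument of \cite{GHLi}, therefore, $|1-\rho|\gg1/\log3Q$.

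Put $s_0=1+1/\log3Q$. Positivity for $\zeta_F(s)L(s)$ gives $L'/L(s_0)\le O(\log3Q)$, so $\sum_\rho\Re(s_0-\rho)^{-1}\ll\log3Q$ by Hadamard's formula. For $1\le s\le s_0$ we have $\Re(s-\rho)^{-1}\ll\Re(s_0-\rho)^{-1}$, and hence $L'/L(s)\le O(\log3Q)$. Thus $L(s_0)\ll L(1)$. Finally $\sum t_\fp\N\fp^{-s_0}\le\log(\zeta_FL)(s_0)$. By \eqref{e:eighth}, replacing $s_0$ by $1$ in the terms with $\N\fp\le Q$ costs $O(1)$.
\end{proof}

The weak subconvex bound of Soundararajan and Thorner \cite{ST} is stated over $\Q$. Since \eqref{e:eighth} is available, their method gives a short proof of what we need.

\begin{lemma}\label{l:weak}
Let $L(s)$ be an Euler product over $\Q$ of degree at most $m$, absolutely convergent for $\Re s>1$. Assume that its completion is entire of order one and satisfies the usual functional equation, with analytic conductor $C\ge 3$, and that its local exponents are at most $1/3$ at all places. Then $L(1/2)\ll_m C^{1/4}$. Write $-L'/L(s)=\sum a(n)\Lambda(n)n^{-s}$. If
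$$\sum_n|a(n)|^2\Lambda(n)\,n^{-1-1/\log C}\le A\log C,$$
then $L(1/2)\ll_{m,A}C^{1/4}(\log C)^{-\delta_0}$, where $\delta_0=\delta_0(m,A)>0$.
\end{lemma}

\begin{proof}
Put $\mathcal L=\log C$, and let $\rho=\beta+i\gamma$ denote the nontrivial zeros. Following \cite{HB}, apply Jensen's formula at $1/2$ in the strip $0\le\Re s\le1$. The harmonic measure on each side is $dt/(2\cosh\pi t)$, and Green's function at $\rho$ is at least $\sin(\pi\beta)/\cosh(\pi\gamma)$. Integrating the Dirichlet series of $\log L$ on $\Re s=1+\varepsilon$ and letting $\varepsilon\to0$ gives
$$\int\frac{\log|L(1+it)|}{\cosh\pi t}\,dt\ll\sum_n|a(n)|\,\Lambda(n)\,n^{-3/2}\ll1.$$
With the functional equation this yields
\begin{equation}\label{e:jensen}
\log|L(1/2)|\le\frac{\mathcal L}4-\sum_\rho\frac{\sin\pi\beta}{\cosh\pi\gamma}+O(1),
\end{equation}
which proves the first claim.

For the second we may take $C$ large. For $s=\sigma+it$ with $1<\sigma\le2$, Hadamard's formula reads
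$$\sum_\rho\Re\frac1{s-\rho}=\frac{\mathcal L}2+\Re\frac{L'}L(s)+O\big(\log(2+|t|)\big).$$
Taking $\sigma=2$, we find $O(\mathcal L+\log(2+|t|))$ zeros with $|\gamma-t|\le1$. It follows that there are $\gg\mathcal L$ zeros with $|\gamma|\le T$, for a suitable constant $T$. By hypothesis $L'/L(s)\ll\mathcal L$ for $\sigma\ge1+1/\mathcal L$. So for $|t|\le T+1$ and $1/\mathcal L\le R\le1$ there are $O(R\mathcal L)$ zeros within $R$ of $1+it$.

Let $\kappa=c\log\mathcal L$ with $c>0$ small, and put $r=\kappa/\mathcal L$. Suppose that $|t|\le T+1$ and that some zero lies within $2r$ of $1+it$. For $s=1+r+it$ and $j\ge1$,
$$D_j(t):=\frac{(-1)^j}{j!}\Big(\frac{L'}L\Big)^{(j)}(s)=\sum(s-\rho)^{-j-1},$$
where the trivial zeros are included. Zeros with $|s-\rho|>300r$ contribute $O(\mathcal L(300r)^{-j})$. The number of other zeros is at most some integer $J$ with $\kappa\le J\ll\kappa$. The S\'os--Tur\'an theorem \cite{STu} says that for at most $J$ complex numbers $z_i$ there is an exponent $e\in[J,2J]$ with $|\sum z_i^e|\ge(\max|z_i|/50)^e$. Hence $|r^{j+1}D_j(t)|\ge e^{-O(\kappa)}$ for some $j<2J$.

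On the other hand, Gallagher's lemma and Chebyshev's bound give
$$\int_{-T-1}^{T+1}\Big|\sum_n c_n\Lambda(n)n^{-it}\Big|^2dt\ll\sum_n n|c_n|^2\Lambda(n)$$
for any $c_n$. Since $(r\log n)^j/j!\le2^jn^{r/2}$, we get $\int_{-T-1}^{T+1}|r^{j+1}D_j(t)|^2dt\ll4^jr^2\mathcal L$. So the $t$ in question have measure at most $re^{O(\kappa)}$. Each of them is within $2r$ of $O(\kappa)$ zeros. Therefore at most $e^{O(\kappa)}\le\mathcal L^{1/2}$ zeros have $\beta\ge1-r$ and $|\gamma|\le T$. By symmetry, $\gg\mathcal L$ zeros have $r\le\beta\le1-r$ and $|\gamma|\le T$. The sum in \eqref{e:jensen} is thus $\gg\kappa$.
\end{proof}

\begin{corollary}\label{c:weak}
There is $\delta_0=\delta_0(F)\in(0,1)$ with the following property. If $\pi$ is not dihedral, and $\varrho$ is a unitary cuspidal representation of $GL(r)$, $r\in\{1,2\}$, unramified outside $S$, then
$$L(1/2,\Ad\pi\times\varrho)\ll C(\varrho)^2\,Q^{r/4}(\log 2Q)^{-\delta_0}.$$
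\end{corollary}

\begin{proof}
The conductor satisfies $C\ll Q^rC(\varrho)^3$, and the exponents are at most $3\theta<1/3$. The first part of Lemma \ref{l:weak} suffices unless $Q$ is large, $C\ge Q^{1/2}$ and $C(\varrho)\le Q$. In that case $\log C\asymp\log Q$, and we check the hypothesis of the second part. At a place $v\notin S$ with $Q_v=1$, the coefficient of $\fp^j$ has square $\ll1+|b_\pi(\fp^j)|^4+|b_\varrho(\fp^j)|^4$, the last term being omitted if $r=1$. So \eqref{e:eighth} applies. Every other place contributes $O(\log q_v)$, as $6\theta<1$. The hypothesis therefore holds with $A$ depending only on $F$.
\end{proof}

\section{A consequence of the triple product formula}\label{s:spectral}

Put $L=L(1,\Ad\pi)$. Let $H'(\tau)$ be the product of the $H(\tau_v)$ over $v\notin S$ with $Q_v=1$. Let $D=\otimes D_v$ and $D'$ act on the vectors of type $\tau$ by $H(\tau)^\eta$ and $H'(\tau)^\eta$ respectively.

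\begin{proposition}\label{p:spectral}
We have $\|\cM D\|\ll Q$. If $\pi$ is not dihedral, then $\|\cM D'\|\lesssim L^{-1}(\log 2Q)^{-\delta_0/2}$. If $\pi$ is dihedral, then $\|\cM\|\ll Q^{-\delta_1}$ for some $\delta_1=\delta_1(F)>0$.
\end{proposition}

\begin{proof}
Expand $\Theta$ in cusp forms and unitary Eisenstein series $u$. There is no residual term. We take the $u$ to be normalized pure tensors, spherical outside $S$, with $K$-types in a fixed finite set. The coefficients are absolutely integrable against every power of the conductor $C(u)$, because $\Psi\in C_c^\infty(X)$. It thus suffices to prove the three bounds, with an extra factor $C(u)^{O(1)}$, for the form
$$B_u(\varphi,\varphi')=\int_Xu\,\varphi\,\overline{\varphi'}.$$

Let $u$ lie in a cuspidal representation $\varrho$. For $v\notin S$ the spherical function of $\varrho_v$ is $\Xi_{s_v}$ with $|\Re s_v-1/2|\le\theta$. Let $\varphi=\otimes W_v$ and $\varphi'=\otimes W_v'$ under a unitary isomorphism $\pi\cong\otimes\pi_v$. Ichino's formula \cite{I} and Lemma \ref{l:triple} give
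$$|B_u(\varphi,\varphi')|^2=c_S\,\frac{L^S(1/2,\varrho)L^S(1/2,\Ad\pi\times\varrho)}{L^S(1,\Ad\pi)^2L^S(1,\Ad\varrho)}\prod_vI_v(W_v,W_v'),$$
where $c_S$ depends only on $F$ and $S$, and
$$I_v(W,W')=\begin{cases}\int\langle gW,W\rangle\overline{\langle gW',W'\rangle}\langle gu_v,u_v\rangle\,dg,&v\in S,\\[2pt]
J^\natural(s_v;W,W')\,J^\natural(1-s_v;W',W),&v\notin S.\end{cases}$$
Ichino's formula is an identity of Hermitian forms on $\pi\otimes\bar\pi$, and its left side has rank at most one. So if $B_u\ne0$, then $I_v=|B_v|^2$ for sesquilinear forms $B_v$, and $B_u$ is a scalar multiple of $\otimes B_v$. The norm of a tensor product of forms is the product of their norms. We estimate these, writing $B_vD_v$ for the form $B_v(D_v\,\cdot\,,\cdot)$.

$\bullet$ Let $v\in S$. The standard bound for matrix coefficients \cite[\S2.5]{MV} gives $\langle gu_v,u_v\rangle\ll\Xi_{1/2}(g)^{1-2\theta-\varepsilon}\ll\Xi_{2/3}(g)$. By Cauchy--Schwarz and Lemma \ref{l:triple},
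$$I_v(W,W')^2\ll\prod_{\sigma\in\{1/3,\,2/3\}}J(\sigma;W,W)\,J(\sigma;W',W').$$
Lemmas \ref{l:convex} and \ref{l:decay} now give $\|B_v\|\ll Q_v^{-1/4}$ and $\|B_vD_v\|\ll1$.

$\bullet$ Let $v\notin S$ and $Q_v>1$. The same two lemmas give $\|B_v\|\le e^{O(1/q_v)}Q_v^{-1/4}$ and $\|B_vD_v\|\ll1$.

$\bullet$ Let $v\notin S$ and $Q_v=1$. The forms $J^\natural(s_v)$ and $J^\natural(1-s_v)$ have norm $1$ on the type of height $1$, and norm $O(H(\tau_v)^{-2\eta})$ on any other type. As $q_v$ is large, $\|B_vD_v\|\le1$.

Since $\sum_{Q_v>1}1/q_v\ll\log\log\log 20Q$, we conclude that
$$\|B_uD'\|\lesssim C(u)^{O(1)}\,Q^{-1/4}L^{-1}\,|L(1/2,\Ad\pi\times\varrho)|^{1/2}.$$
The same holds for $\|B_uD\|$ with $Q^\varepsilon$ in place of $Q^{-1/4}$.

Next let $u$ be the Eisenstein series of a section $f$ with $f(n(x)a(y)k)=\chi(y)|y|^{1/2}f(k)$, where $\chi$ is unitary. Unfolding and analytic continuation give
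$$B_u=c_S'\,\frac{L^S(1/2,\chi)L^S(1/2,\Ad\pi\otimes\chi)}{L^S(1,\chi^2)L^S(1,\Ad\pi)}\bigotimes_vB_v.$$
For $v\notin S$ we have $B_v=J^\natural(s_v)$ with $\Re s_v=1/2$. For $v\in S$ the form $B_v$ is $J(1/2)$ with the bounded factor $\chi_v(y)f_v(k)$ inserted. The same local estimates apply. We obtain the same two bounds, with $|L(1/2,\Ad\pi\otimes\chi)|$ as the last factor.

If $\pi$ is not dihedral, the proposition follows from Corollary \ref{c:weak} and $L\gg1/\log 2Q$. If $\pi$ is dihedral, then $\Ad\pi$ is an isobaric sum of representations $\pi_i$ of $GL(1)$ and $GL(2)$. For $\varrho$ on $GL(r)$, $r\le2$, the theorems of Michel and Venkatesh \cite[Theorems 1.1, 1.2]{MV} give $L(1/2,\pi_i\times\varrho)\ll C(\varrho)^{O(1)}C(\pi_i)^{r/4-c}$ with $c>0$. Moreover $L\gg_\varepsilon Q^{-\varepsilon}$, by Siegel's theorem and the absence of exceptional zeros for cusp forms on $GL(2)$ \cite{HR}. This completes the proof.
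\end{proof}

\section{Shifted sums of Hecke eigenvalues}\label{s:sieve}

Put $b=\delta_0/4$. In this section $\pi$ is not dihedral, $Q$ is large, and
\begin{equation}\label{e:Lsmall}
L\le(\log Q)^{-b}.
\end{equation}
Let $\Sigma\supset S$ be a finite set which contains all $v$ with $Q_v>1$, and whose finite members satisfy $\prod q_v\le Q^{O(1)}$. Ideals and their norms now refer to the ring $\fo_\Sigma$ of $\Sigma$-integers. Let $g$ be the multiplicative function with $g(\fp^j)=|\lambda(\fp^j)|$. Write $g(\alpha)=g(\alpha\fo_\Sigma)$ and $g(0)=0$. Set
$$\ell=\log\log Q,\qquad u=\ell/\sqrt{\log\ell},\qquad z=Q^{1/u},\qquad\cP=\{\fp\notin\Sigma:\N\fp\le z\},$$
$$f(t)=t+\tfrac12-\tfrac32t^{2/3},\qquad\cG=\sum_{\fp\in\cP}\frac{f(t_\fp)}{\N\fp}.$$
We have $\sum_\cP1/\N\fp=\ell+O(\log\ell)$, so \eqref{e:second} gives
\begin{equation}\label{e:euler}
\exp\sum_{\fp\in\cP}\frac{t_\fp-1}{\N\fp}\lesssim L.
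\end{equation}
By \eqref{e:Lsmall}, the mean of $t_\fp$ over $\cP$, weighted by $1/\N\fp$, is at most $1-b+o(1)$. Now $f(1)=f'(1)=0$ and $f''(t)=t^{-4/3}/3$. Jensen's inequality therefore gives
\begin{equation}\label{e:G}
(b^2/6-o(1))\,\ell\le\cG\ll\ell.
\end{equation}

For $y\in F_\Sigma^\times$ let $\fB(y)$ be the set of nonzero $\alpha\in\fo_\Sigma$ with $|\alpha|_v\le|y_v|_v$ for all $v\in\Sigma$. Put $x=|y|$. By the unit theorem and the finiteness of the class group, the usual lattice point counts hold uniformly in the shape of this box. An ideal $\fd$ has $O(x/\N\fd)$ elements in $\fB(y)$. If $\N\fd\le x$, each class modulo $\fd$ has
\begin{equation}\label{e:count}
c_F\,x/\N\fd+O\big((x/\N\fd)^{1-1/d}\big)
\end{equation}
elements in $\fB(y)$. For $h\in\fo_\Sigma$ put $\Delta=\prod_{v\in\Sigma}\max(1,|h/y_v|_v)$. The nonzero elements of $\fB(y)+h$ lie in a box $\fB(y')$ with $|y'|\ll x\Delta$. As $\theta<1/8$, we have the trivial bound
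\begin{equation}\label{e:trivial}
\sum_{\alpha\in\fB(y)}g(\alpha)g(\alpha+h)\ll x^{5/4}\Delta^{1/8}.
\end{equation}

\begin{proposition}\label{p:sieve}
Fix $A\ge1$ and suppose $Q^{1/8}\le x\le Q^A$. If $h\ne0$ has $\nu(h)$ prime factors outside $\Sigma$, then
$$\sum_{\alpha\in\fB(y)}g(\alpha)g(\alpha+h)\lesssim e^{O(\nu(h))}\Delta^{1/2}\,xL\,e^{-\cG}.$$
Furthermore,
$$\sum_{\alpha\in\fB(y)}g(\alpha)^2\lesssim xL\,e^{\cG}.$$
\end{proposition}

\begin{proof}
Note that $Le^{-\cG}\ge(\log Q)^{-O(1)}$. So by \eqref{e:trivial} we may assume $\Delta\le Q^{A+3}$, and then all norms below are $Q^{O(1)}$. Write $\alpha\fo_\Sigma=\fs(\alpha)\fr(\alpha)$, where $\fs(\alpha)$ is composed of primes in $\cP$ and $\fr(\alpha)$ is composed of the other primes.

{\bf (1)} {\it Large primes.} We have $g(\fp^j)\le(j+1)(1+g(\fp))\N\fp^{(j-1)\theta}$ and $8\theta<1$. Hence for $k\in\{2,8\}$, \eqref{e:eighth} gives
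\begin{equation}\label{e:rough}
\sum_{\N\fr\le Q^{O(1)}}\frac{g(\fr)^k}{\N\fr}\le\exp O\bigg(\sum_{z<\N\fp\le Q^{O(1)}}\frac{1+t_\fp^4}{\N\fp}\bigg)=e^{O(u)}\lesssim1,
\end{equation}
where $\fr$ has no prime factor in $\cP$. So $g(\fr(\alpha))^8$ has sum $\lesssim x$ over $\fB(y)$, and sum $\lesssim x\Delta$ over $\fB(y')$.

{\bf (2)} {\it Large smooth parts.} Put $\epsilon=(\log u)/(2\log z)$. For $\fp\in\cP$ we have $\N\fp^\epsilon-1\le\sqrt u\,\log\N\fp/\log z$. H\"older's inequality and \eqref{e:eighth} give $\sum_\cP t_\fp(\log\N\fp)/\N\fp\ll u^{1/4}\log z$. Thus $\sum_\cP t_\fp\N\fp^{\epsilon-1}\ll\ell+u^{3/4}\ll\ell$, and Rankin's trick yields
$$\sum_{\N\fs>x^{1/10}}\frac{g(\fs)^2}{\N\fs}\le x^{-\epsilon/10}e^{O(\ell)}\le\exp\Big(-\frac{u\log u}{160}+O(\ell)\Big),$$
where $\fs$ is composed of primes in $\cP$. This is smaller than every power of $1/\log Q$. By \eqref{e:rough} and Cauchy--Schwarz, we may therefore discard the terms in which $\fs(\alpha)$ or $\fs(\alpha+h)$ has norm greater than $x^{1/10}$. The cost is $O_R(x\Delta^{1/2}(\log Q)^{-R})$ for every $R$.

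{\bf (3)} {\it The shifted sum.} Fix $\fs(\alpha)=\fd_1$ and $\fs(\alpha+h)=\fd_2$, both of norm at most $x^{1/10}$. Then $(\fd_1,\fd_2)$ divides $h$, and $\alpha$ lies in one class modulo $[\fd_1,\fd_2]$. Also $\alpha$ avoids two classes modulo each $\fp\in\cP$ which does not divide $h\fd_1\fd_2$. By \eqref{e:count} and the upper bound sieve, the number of such $\alpha$ is $\lesssim x/(\N[\fd_1,\fd_2](\log Q)^2)$. Sum this with the weight $g(\fd_1)^{4/3}g(\fd_2)^{4/3}$. Each prime dividing $h$ contributes a bounded Euler factor, and we find
$$\sum_\alpha g(\fs(\alpha))^{4/3}g(\fs(\alpha+h))^{4/3}\lesssim e^{O(\nu(h))}\,x\,\exp\sum_{\fp\in\cP}\frac{2(t_\fp^{2/3}-1)}{\N\fp}.$$
Apply H\"older's inequality with exponents $4/3$, $8$, $8$, and use step (1). Since $\frac32(t^{2/3}-1)=t-1-f(t)$, the first claim follows from \eqref{e:euler}.

{\bf (4)} {\it The diagonal sum.} Define multiplicative functions by $g_1(\fp)=\min(t_\fp,1)$ and $g_2(\fp)=t_\fp-g_1(\fp)$, with $g_1(\fp^j)=0$ and $g_2(\fp^j)=g(\fp^j)^2$ for $j\ge2$. Then $g^2\le g_1*g_2$. Fix $\ff$ composed of primes in $\cP$. If $\N(\ff\fd)\le x^{1/10}$, the sieve shows that $\lesssim x/(\N(\ff\fd)\log Q)$ elements have $\fs(\alpha)=\ff\fd$. By \eqref{e:rough}, the sum of $g(\fr(\alpha))^8$ over the multiples of $\ff$ in $\fB(y)$ is $\lesssim x/\N\ff$. H\"older's inequality with exponents $4/3$ and $4$ gives
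$$\sum_{\ff\mid\alpha,\ \N\fs(\alpha)\le x^{1/10}}g_1\big(\fs(\alpha)/\ff\big)\,g(\fr(\alpha))^2\lesssim\frac x{\N\ff}\exp\sum_{\fp\in\cP}\frac{\frac34(g_1(\fp)^{4/3}-1)}{\N\fp}.$$
Multiply by $g_2(\ff)$ and sum over $\ff$. The result is $\lesssim x\exp\sum_\cP(t_\fp-1+f_1(t_\fp))/\N\fp$, where
$$f_1(t)=\tfrac34(t^{4/3}-1)-(t-1)\quad(t\le1),\qquad f_1(t)=0\quad(t>1).$$
Both $f_1$ and $f$ vanish to second order at $1$, and on $(0,1)$ we have $f_1''=t^{-2/3}/3\le f''$. Hence $f_1\le f$, and \eqref{e:euler} gives the second claim.
\end{proof}

\section{Fourier expansions at all cusps and the proof of Theorem \ref{t:main}}\label{s:proof}

It suffices to prove that $\|\cM\|\ll(\log 2Q)^{-\delta}$. This gives the theorem for $H\le Q^{2/\eta}$. For larger $H$, the first part of Proposition \ref{p:spectral} gives the bound $QH^{-\eta}\le H^{-\eta/2}$. By the other two parts of that proposition, we may assume that $Q$ is large, that $\pi$ is not dihedral, and that \eqref{e:Lsmall} holds.

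Let $P$ be the projection onto the types with $H(\tau)\le Q^{2/\eta}$ and $H'(\tau)\le(\log Q)^{2/\eta}$. Proposition \ref{p:spectral} shows that $\|\cM(1-P)\|\ll1/\log Q$. The self-adjoint operator $P\cM P$ has finite rank and commutes with $K_v$ for $v\notin S$. So it is enough to bound $\langle\cM\varphi,\varphi\rangle$ for a unit vector $\varphi=P\varphi$ which has a single type $\tau_v$ at each $v\notin S$. Put
$$\Sigma=S\cup\{v\notin S:H(\tau_v)>1\}.$$
This set satisfies the hypotheses of section \ref{s:sieve}, and only $o(\ell)$ of its places have $Q_v=1$.

Write $\varphi(g)=\sum_{\alpha\in F^\times}W(a(\alpha)g)$. As $k$ runs over $K$, the numbers $W(a(\alpha y)k)$ are the Fourier coefficients of $\varphi$ at the various cusps. Since the Whittaker function factors, they are multiplicative away from $\Sigma$ at every cusp (see \cite{GHLe} for the classical form of this fact). For $y\in F_\Sigma^\times$ they vanish unless $\alpha\in\fo_\Sigma$, and then
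\begin{equation}\label{e:factor}
|W(a(\alpha y)k)|=\rho_0\,|W_\Sigma(a(\alpha y)k)|\,\frac{g(\alpha)}{|\alpha|_\Sigma^{1/2}},\qquad
\rho_0^2\asymp\frac1L\prod_{v\in\Sigma,\ v<\infty}L_v(1)\lesssim\frac1L.
\end{equation}
Here $W_\Sigma$ is a unit vector in $\otimes_{v\in\Sigma}\pi_v$, and $\rho_0$ is given by the Rankin--Selberg formula for $\|\varphi\|$. For $\xi\in F_\Sigma^\times$ put
$$\Phi(\xi)=\int_K|W_\Sigma(a(\xi)k)|^2dk,\qquad m(\xi)=\prod_{v\in\Sigma}\max(1,|\xi_v|_v^{-1/2}).$$

\begin{lemma}\label{l:moments}
With respect to $d^\times\xi$ we have
$$\int\Phi\,m\lesssim1,\qquad\int\Phi\,m\,|\xi|^{-1/4}\ll_\varepsilon Q^{-1/8+\varepsilon},\qquad\int\Phi\,m\,|\xi|^{1/2}\ll Q^{O(1)}.$$
\end{lemma}

\begin{proof}
Each integral is the value at $W_\Sigma$ of a tensor product of $K_v$-invariant Hermitian forms, so we bound the local norms. In the first integral they are $O(1)$ by Lemma \ref{l:convex}. If $v\notin S$ and $Q_v>1$, they are at most
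$$1+q_v^{-1/4}\|J(1/4)\|=1+O\big(q_v^{-1/4}Q_v^{-3/8}\big)=1+O(1/q_v).$$
In the second integral they are at most $\|J(3/4)\|+\|J(1/4)\|\ll Q_v^{-1/8}$. In the third we consider one type $\tau$ at a time. At a finite place $\Phi$ is supported in $|\xi_v|\ll H(\tau_v)$. At an archimedean place, multiplication by $\xi_v$ is the action of an element of the complexified Lie algebra. By the Casimir operator its norm on $\tau_v$ is $\ll H(\tau_v)+Q_v^{1/2}$. It remains to recall that $H(\tau)\le Q^{2/\eta}$.
\end{proof}

Fix a compact set $\cU\subset F_S^\times$ such that $F^\times\cU\prod_{v\notin S}\fo_v^\times$ contains every idele whose norm is in $[1,2]$. For $Y>0$, multiply the archimedean coordinates of $\cU$ by $Y^{-1/d}$, and call the result $\cU_Y$. Put
$$\cS(h,Y)=\int_{\cU_Y}\int_K\sum_{\alpha\ne0,-h}\big|W(a(\alpha y)k)\,W(a((\alpha+h)y)k)\big|\,dk\,d^\times y.$$
Write $\langle h\rangle=1+\|h\|Y^{-1/d}$, where $\|\cdot\|$ is a fixed norm on $F\otimes\R$.

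\begin{lemma}\label{l:S}
Fix a fractional ideal $\mathfrak m\subset\fo_S$ of $F$. For $0\ne h\in\mathfrak m$ and $1\le Y\le Q$, and for $V\ge1$,
$$\cS(h,Y)\lesssim e^{O(\nu(h))}\langle h\rangle^{d/2}e^{-\cG},\qquad\cS(0,1/V)\lesssim e^{\cG}+V^{1/4}.$$
\end{lemma}

\begin{proof}
By \eqref{e:factor} and the inequality of the means, $\cS(h,Y)$ is bounded by the sum, over both signs, of
$$\rho_0^2\sum_{0\ne\alpha\in\fo_\Sigma}\frac{g(\alpha)g(\alpha\pm h)}{|\alpha|_\Sigma}\int_{\cU_Y}\Phi(\alpha y)\,d^\times y.$$
Partition $F_\Sigma^\times$ into cells $\mathcal C$, by fixing the absolute value at each finite place and a dyadic range for it at each archimedean place. The $\alpha$ in one cell lie in a box of size $x\asymp|\alpha|_\Sigma$. For such $\alpha$ the last integral is at most the integral of $\Phi$ over $\mathcal C\,\cU_Y$. These sets have bounded overlap, and for $\xi\in\mathcal C\,\cU_Y$ we have $x\asymp Y|\xi|$ and $\Delta^{1/2}\ll\langle h\rangle^{d/2}m(\xi)$. Proposition \ref{p:sieve} and \eqref{e:trivial} give, for all $x$,
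$$\frac1x\sum_{\alpha\in\mathcal C}g(\alpha)g(\alpha\pm h)\lesssim e^{O(\nu(h))}\Delta^{1/2}\Big(Le^{-\cG}+Q^{1/16}x^{-1/4}+Q^{-A/4}x^{1/2}\Big).$$
For $h=0$ the same holds with $e^{\cG}$ in place of $e^{-\cG}$ and without the first two factors. Sum over the cells by Lemma \ref{l:moments}, with $A$ large. The last two terms in the bracket contribute $O(Q^{-1/20}Y^{-1/4}+Q^{-1})$, and both claims follow.
\end{proof}

We now complete the proof by the unfolding argument of Holowinsky \cite{Ho}. Let $\operatorname{ht}(g)=\max_{\gamma\in G(F)}\mathbf y(\gamma g)$. By Parseval's formula, the mass of $|\varphi|^2$ on the set $V\le\operatorname{ht}\le2V$ is $\ll V^{-1}\cS(0,1/V)$. Use Lemma \ref{l:S} for dyadic $V\ge e^{\cG}$, and use $\|\varphi\|=1$ below this height. We obtain
\begin{equation}\label{e:escape}
\int_X|\varphi|^2\operatorname{ht}^{1/2}\lesssim e^{\cG/2}.
\end{equation}

Take $Y=e^{3\cG/2}$, which is at most $(\log Q)^{O(1)}$. Fix a nonnegative $w\in C_c^\infty((1,2))$, normalized so that
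$$E_Y(g)=\frac1Y\sum_{\gamma\in B(F)\bs G(F)}w\big(Y\mathbf y(\gamma g)\big)$$
has mean $1$. Write $E_Y$ as a Mellin integral of the spherical Eisenstein series and move the contour to $\Re s=1/2$. On that line the series is $\ll|s|^{O(1)}\operatorname{ht}^{1/2}$. Hence $E_Y=1+O((\operatorname{ht}/Y)^{1/2})$, and \eqref{e:escape} gives
$$\Big|\langle\cM\varphi,\varphi\rangle-\int_X\Theta E_Y|\varphi|^2\Big|\lesssim e^{-\cG/4},\qquad\int_XE_Y|\varphi|^2\ll1.$$

Unfold $E_Y$, and expand $\Theta(n(x)a(y)k)$ in a Fourier series on $F\bs\A$. By the spectral expansion of $\Theta$, its constant term is $O(|y|^{1/2})$. This term contributes
$$O\Big(Y^{-1/2}\int_XE_Y|\varphi|^2\Big)=O(Y^{-1/2}).$$
For $h\ne0$ let $c_h$ be the supremum of the absolute value of the $h$-th coefficient, over $y\in\cU_Y$ and $k\in K$. It vanishes unless $h$ lies in a fixed fractional ideal $\mathfrak m\subset\fo_S$. A derivative in $x_\infty$ costs $O(Y^{1/d})$, and an invariant derivative in $y_\infty$ costs $O(1)$. So Parseval's formula, the Sobolev inequality in $y_\infty$, and the $K$-finiteness of $\Theta$ give
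$$\sum_hc_h^2\,\langle h\rangle^{4d}\ll1.$$
By Lemma \ref{l:S} and Cauchy--Schwarz, the nonconstant terms contribute
$$\ll\sum_{0\ne h\in\mathfrak m}c_h\,\cS(h,Y)\lesssim e^{-\cG}\Big(\sum_{0\ne h\in\mathfrak m}e^{O(\nu(h))}\langle h\rangle^{-3d}\Big)^{1/2}\lesssim Y^{1/2}e^{-\cG}=e^{-\cG/4}.$$
Thus $|\langle\cM\varphi,\varphi\rangle|\lesssim e^{-\cG/4}$. In view of \eqref{e:G}, Theorem \ref{t:main} follows with $\delta=b^2/25$. \qed

\section{A classical interpretation for newforms}\label{s:classical}

The level of a newform may be large while $Q$ stays bounded, as happens for the twists of a fixed form. The parameter $H$ in Theorem \ref{t:main} covers this case.

\begin{corollary}\label{c:new}
Let $\pi$ have conductor $\mathfrak n$, and let $\varphi\in\pi$ be a unit vector which is a newvector at every finite place. For $\Psi$ as in Theorem \ref{t:main},
$$\int_X(\Psi-\Psi_0)\,|\varphi|^2\ll_{F,\Psi}\big(\log(2Q\,\N\mathfrak n)\big)^{-\delta}.$$
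\end{corollary}

\begin{proof}
Suppose that the newvector of $\pi_v$ has a nonzero component of height $q_v^m$. This component is fixed by $K^1_v(m)$ and by $a(\fo_v^\times)$. Hence it is fixed by the matrices in $K_v$ which are congruent to $\left(\begin{smallmatrix}*&0\\0&1\end{smallmatrix}\right)$ modulo $\fp_v^m$. A diagonal translate of it is then fixed by the matrices in $K_v$ which are congruent to $\left(\begin{smallmatrix}*&*\\0&1\end{smallmatrix}\right)$ modulo $\fp_v^{2m}$. So the conductor of $\pi_v$ divides $\fp_v^{2m}$, and we may take $H=(\N\mathfrak n)^{1/2}$.
\end{proof}

For example, take $F=\Q$. Let $\phi$ be a Hecke--Maass newform of any weight, level $N$, character $\chi\pmod N$ and Laplace eigenvalue $\lambda$. This includes $y^{k/2}$ times a holomorphic newform of weight $k\ge1$. Fix $N_0$ dividing $N$, and let $\Psi\in C_c^\infty(\Gamma_0(N_0)\bs\mathfrak h)$, where $\mathfrak h$ is the upper half plane with its invariant measure $\mu$. Then $\Psi_0$ is constant, and the corollary reads
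$$\frac{\int_{\Gamma_0(N)\bs\mathfrak h}\Psi|\phi|^2\,d\mu}{\int_{\Gamma_0(N)\bs\mathfrak h}|\phi|^2\,d\mu}=\frac{\int_{\Gamma_0(N_0)\bs\mathfrak h}\Psi\,d\mu}{\mu(\Gamma_0(N_0)\bs\mathfrak h)}+O_\Psi\Big(\big(\log(2N(1+|\lambda|))\big)^{-\delta}\Big).$$

\vskip 5pt\noindent
{\bf Remark:} We have not tried to optimize $\delta$. Siegel's theorem is used only when $\pi$ is dihedral.

\end{document}
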